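\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{on unique factorization for free convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the free convolution of two singular probability measures
determines both of them, up to order and translation. With three or more
singular factors uniqueness can fail, but it holds generically, and there
are only finitely many factorizations, all of the same length. The proof
uses a monodromy group for inner functions.
\end{abstract}

\maketitle

\section{Introduction}

Free convolution $\boxplus$ (defined in \cite{VDN,BV93}) turns the
probability measures on $\mathbb{R}$ into a commutative semigroup whose
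units are the point masses. Its primes are the \emph{freely
indecomposable} measures. Chistyakov and G\"{o}tze \cite{CG} noted that
finitely supported measures are of this kind, and Bercovici and Wang
\cite{BW} extended this to all measures having two atoms with no mass
between them. By a theorem of Belinschi \cite{Bel}, every measure which is
\emph{singular} relative to Lebesgue measure is indecomposable. Moreover,
every measure is the free convolution of an infinitely divisible measure
and at most countably many indecomposable ones \cite{CG,Wil}.

These results do not say when a factorization is unique. For classical
convolution, uniqueness fails already for two finitely supported primes:
the uniform law on $\{0,\dots,5\}$ is the convolution of the uniform laws
on $\{0,1\}$ and $\{0,2,4\}$, and also of those on $\{0,3\}$ and
$\{0,1,2\}$. For free convolution, the question is whether the limiting
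spectrum of $A+UBU^{*}$, with $U$ a Haar unitary matrix, determines the
spectra of both $A$ and $B$. The earlier work we know on such blind
deconvolution problems concerns special models. Hayase \cite{Hay} proved
identifiability for compound Wishart and signal-plus-noise matrices, and
Ying \cite{Ying} gave numerical methods for one-parameter families.

In this paper we prove that, if $\mu_{1},\mu_{2},\nu_{1},\nu_{2}$ are
singular and
\[
\mu_{1}\boxplus\mu_{2}=\nu_{1}\boxplus\nu_{2},
\]
then $\nu_{1},\nu_{2}$ are translates of $\mu_{1},\mu_{2}$ in some order.
No assumption is made on supports or moments. More generally, consider the
factorizations of a given measure as
$\rho\boxplus\mu_{1}\boxplus\cdots\boxplus\mu_{n}$, where $\rho$ is
infinitely divisible and the $\mu_{j}$ are singular and not point masses.
We show (Theorem \ref{thm:add}) that, up to order and translations, they
all have the same $\rho$, the same $n$, and the same numbers of points in
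the supports of the $\mu_{j}$. The number of factorizations is bounded in
terms of $n$. There is just one if $n\le2$, or if the Cauchy transforms of
the $\mu_{j}$ have disjoint sets of critical values. An example shows that
uniqueness can fail for $n=3$, and an arbitrarily small absolutely
continuous part can destroy it for $n=2$. The same theorem holds for the
multiplicative convolutions $\boxtimes$ on $\mathbb{R}_{+}=[0,+\infty)$
and on the unit circle $\mathbb{T}$. Infinite products are not considered.

The proof converts an identity between free convolutions into an identity
between indicator functions of subgroups of a monodromy group. The use of
monodromy, and of the cycle at infinity, goes back to Ritt \cite{Ritt};
see \cite{NW} for finite Blaschke products. Relations among subgroups play
a similar role for Jacobians in \cite{KR}. The functions we meet are
arbitrary inner functions, which need not be coverings over any open set,
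so the group must first be constructed. For this we combine a
potential-theoretic argument in the spirit of Heins \cite{Heins} with the
back-and-forth method of model theory. A different substitute for
monodromy was studied by Stephenson \cite{Ste}.

\section{Additive Free Convolution}

All measures are Borel probability measures. The reciprocal Cauchy
transform
\[
F_{\mu}(z)=\left(\int_{\mathbb{R}}\frac{d\mu(t)}{z-t}\right)^{-1}
\]
maps the upper half-plane $\mathbb{C}^{+}$ into itself, and
$F_{\mu}(iy)/iy\to1$ as $y\to+\infty$. The following facts are taken from
\cite{BV93}.

\begin{thm}\label{thm:BV}
Set $V_{\beta}=\{w:\,|\Re w|<\Im w,\ \Im w>\beta\}$.
\begin{enumerate}
\item For large $\beta$, $F_{\mu}$ has an analytic right inverse
$F_{\mu}^{-1}$ on $V_{\beta}$ such that
$\varphi_{\mu}(w)=F_{\mu}^{-1}(w)-w$ is $o(w)$ as $w\to\infty$ in
$V_{\beta}$. The function $\varphi_{\mu}$ determines $\mu$.
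\item $\varphi_{\mu\boxplus\nu}=\varphi_{\mu}+\varphi_{\nu}$ on
$V_{\beta}$ for large $\beta$.
\item If $\rho$ is $\boxplus$-infinitely divisible, $\varphi_{\rho}$
continues analytically to $\mathbb{C}^{+}$.
\end{enumerate}
\end{thm}

Our lemmas will serve for all three convolutions, so we let $\Omega$ be
either $\mathbb{C}^{+}$ or the unit disk $\mathbb{D}$, and we denote by
$g$ its Green function. An analytic map $f:\Omega\to\Omega$ is
\emph{inner} if almost all its boundary values lie in $\partial\Omega$.
Its \emph{degree} is $d$ if it is conformally equivalent to a Blaschke
product with $d<\infty$ zeros, and $\infty$ otherwise. Stieltjes inversion
shows that $F_{\mu}$ is inner precisely when $\mu$ is singular. Its degree
is then the number of points in the support of $\mu$, all infinite
cardinals being denoted by $\infty$.

Every nonconstant analytic map $f:\Omega\to\Omega$ satisfies
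\begin{equation}\label{eq:green}
\sum_{f(z)=w}g(\zeta,z)\le g(f(\zeta),w),\qquad\zeta,w\in\Omega,
\end{equation}
where solutions are counted with multiplicity. If $f$ is inner, Frostman's
theorem \cite[Chapter II]{Gar} states that, for almost every $w$, equality
holds for all $\zeta$. For such $w$ the number of solutions is the degree
of $f$. We also use the facts that a superharmonic function
$v\not\equiv+\infty$ on a connected surface is infinite only on a polar
set, that polar sets have zero area, and that closed polar sets are
removable for bounded analytic functions \cite[Chapter 3]{Ran}.

\begin{lem}\label{lem:barrier}
Let $f$ be inner. There is a positive superharmonic function
$s\not\equiv+\infty$ on $\Omega$ such that, for all $M<\infty$ and all
compact $Q\subset\Omega$, the set $\{z:\,s(z)\le M,\ f(z)\in Q\}$ is
compact and contains no critical point of $f$.
\end{lem}

\begin{proof}
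Choose $w$ giving equality in (\ref{eq:green}), and let $z_{k}$ be its
preimages. Let $p_{l}$ be the critical points of $f$, and set
\[
s(\zeta)=\sum_{k}m_{k}\,g(\zeta,z_{k})+\sum_{l}\varepsilon_{l}\,g(\zeta,p_{l}).
\]
We can choose $\varepsilon_{l}>0$ and $m_{k}\ge1$, with $m_{k}\to\infty$
if the first sum has infinitely many terms, so that $s$ is finite at some
point. Then $s$ is superharmonic, and the set in question is closed in
$\Omega$ and omits each $p_{l}$. This suffices if the degree is finite.
Otherwise, let $\zeta$ leave every compact subset of $\Omega$ while
$f(\zeta)\in Q$. Each $g(\zeta,z_{k})$ tends to zero, whereas
$\sum_{k}g(\zeta,z_{k})\ge\delta=\min_{Q}g(\cdot,w)>0$. Hence
$\liminf s(\zeta)\ge\delta\inf_{k>N}m_{k}$ for every $N$, that is,
$s(\zeta)\to+\infty$.
\end{proof}

From now on we fix inner functions $f_{1},\dots,f_{r}$ on $\Omega$, of
degrees $d_{1},\dots,d_{r}$. Given a sequence $I=(i_{1},\dots,i_{k})$ of
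indices, possibly empty or with repetitions, define
\[
Z_{I}=\{(w;z_{1},\dots,z_{k})\in\Omega^{k+1}:\,f_{i_{l}}(z_{l})=w,\
f_{i_{l}}'(z_{l})\ne0\text{ for all }l\}.
\]
This is a one-dimensional complex manifold with countably many components,
on which $w$ is a local coordinate. Note that $Z_{\varnothing}=\Omega$ and
each $Z_{(i)}$ is connected. When $i_{l}=i_{m}$, the condition
$z_{l}=z_{m}$ defines an open and closed subset of $Z_{I}$.

\begin{lem}\label{lem:polar}
Let $X'$ be a component of $Z_{(I,i)}$, let $\pi$ delete the last
coordinate, and let $X$ be the component of $Z_{I}$ containing $\pi(X')$.
Then $X\setminus\pi(X')$ is a closed polar set.
\end{lem}

\begin{proof}
The map $\pi$ is locally biholomorphic, so $\pi(X')$ is open. Let $s$ be
given by Lemma \ref{lem:barrier} for $f_{i}$, and set
\[
v(x)=\inf\{s(z):\,(x,z)\in X'\},\qquad x\in X,
\]
so that $v=+\infty$ outside $\pi(X')$. Fix $x_{0}\in X$ and $M<\infty$.
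The points $(x_{0},z)\in X'$ with $s(z)\le M$ form a compact discrete set,
hence a finite one. Let $x\mapsto(x,u_{k}(x))$, $1\le k\le p$, be the
local inverses of $\pi$ through these points.

Suppose that $x_{n}\to x_{0}$, $(x_{n},\zeta_{n})\in X'$, and
$s(\zeta_{n})\le M$. By Lemma \ref{lem:barrier}, a subsequence of
$\zeta_{n}$ converges to a point $\zeta$ with $s(\zeta)\le M$ and
$f_{i}'(\zeta)\ne0$. Then $(x_{0},\zeta)\in X'$, and so
$\zeta_{n}=u_{k}(x_{n})$ for some $k$ and all large $n$ in this
subsequence. It follows that
\[
\min(v,M)=\min(M,s\circ u_{1},\dots,s\circ u_{p})
\]
near $x_{0}$. Thus $\min(v,M)$ is superharmonic for every $M$, and
therefore so is $v$. Since $s$ is finite on a dense set,
$v\not\equiv+\infty$, and $\{v=+\infty\}$ is polar.
\end{proof}

Call $w_{0}\in\Omega$ \emph{generic} if it is not a critical value of any
$f_{i}$, if it gives equality in (\ref{eq:green}) for each $f_{i}$, and if
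none of the countably many sets $X\setminus\pi(X')$ has a point over
$w_{0}$. Almost every point is generic. Fix such a point, and set
$Y_{i}=f_{i}^{-1}(w_{0})$; this set has $d_{i}$ elements. Let $\Gamma$ be
the group of all $r$-tuples $\gamma$ of permutations of
$Y_{1},\dots,Y_{r}$ with the following property: for every $I$ and every
point $(w_{0};z_{1},\dots,z_{k})$ of $Z_{I}$, the point
$(w_{0};\gamma z_{1},\dots,\gamma z_{k})$ lies in the same component.

\begin{lem}\label{lem:galois}
Every component of every $Z_{I}$ has points over $w_{0}$, and these points
form a single orbit of $\Gamma$. Moreover, there is $\theta\in\Gamma$
which acts as a $d_{i}$-cycle on $Y_{i}$ whenever $d_{i}<\infty$.
\end{lem}

\begin{proof}
The existence of points over $w_{0}$ follows from genericity, by induction
on the length of $I$. Write $a\sim b$ if $a$ and $b$ are points over
$w_{0}$ in the same component of some $Z_{I}$. In that case
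$a_{l}\mapsto b_{l}$ is a well-defined partial injection of each $Y_{i}$.
Given $a'\in Y_{i}$, genericity shows that $b$ belongs to the projection
of the component of $(a,a')$. Hence $(a,a')\sim(b,b')$ for some
$b'\in Y_{i}$. By symmetry we may prescribe $b'$ instead of $a'$. Since
the $Y_{i}$ are countable, alternating these two steps extends
$a_{l}\mapsto b_{l}$ to a tuple $\gamma$ of permutations. The relation
$\sim$ is preserved when coordinates are deleted, permuted or repeated, so
$\gamma\in\Gamma$.

For the last assertion take $\Omega=\mathbb{D}$. The functions of finite
degree are unramified coverings over some annulus $\{t<|w|<1\}$, and the
preimage of this annulus under each of them is connected. Consider a loop
at $w_{0}$ which avoids their critical values, runs out to the annulus,
goes once around it, and returns the same way. Continuation along this
loop permutes each finite $Y_{i}$ cyclically. Now apply the first
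assertion to a tuple listing all the elements of the finite sets $Y_{i}$.
\end{proof}

Next we fix a component $X$ of $Z_{(1,\dots,r)}$ and a point
$a=(w_{0};a_{1},\dots,a_{r})$ of $X$. The stabilizer $H_{i}$ of $a_{i}$
has index $d_{i}$ in $\Gamma$. We say that $i$ and $j$ are
\emph{equivalent} if $z_{j}=\chi(z_{i})$ on $X$ for a conformal
automorphism $\chi$ of $\Omega$; this implies $f_{j}\circ\chi=f_{i}$.
Recall that two subgroups are \emph{commensurable} if their intersection
has finite index in both.

\begin{lem}\label{lem:corr}
\textup{(1)} If $H_{i}=H_{j}$, then $i$ and $j$ are equivalent.

\textup{(2)} Let $A\subset\{1,\dots,r\}$. Assume that the groups $H_{k}$,
$k\in A$, are pairwise commensurable, and that no two of the functions
$f_{k}$, $k\in A$, have a common critical value. Then each $H_{i}$,
$i\in A$, is generated by those of its elements which belong to all but at
most one of the $H_{k}$, $k\in A$.
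\end{lem}

\begin{proof}
Take $\Omega=\mathbb{D}$, and suppose that $d=[H_{i}:H_{i}\cap H_{j}]$ is
finite. Call $u$ a \emph{partner} of $z$ if $(f_{i}(z);z,u)$ lies in the
component of $Z_{(i,j)}$ through $(w_{0};a_{i},a_{j})$. By Lemma
\ref{lem:galois}, every point of $Y_{i}$ has exactly $d$ partners. No
point of $\mathbb{D}$ has more. Indeed, $d+1$ distinct partners would give
a point of $Z_{(i,j,\dots,j)}$, and its component would have a point over
$w_{0}$ with the same property.

Apply Lemma \ref{lem:polar} $d$ times, starting with the component
determined by $a_{i}$ and its $d$ partners. We obtain an open set $U$,
with $\mathbb{D}\setminus U$ polar, on which $z$ has exactly $d$ partners
$u_{1}(z),\dots,u_{d}(z)$, and these are locally analytic. The
coefficients of
\[
P_{ij}(z,u)=(u-u_{1}(z))\cdots(u-u_{d}(z))
\]
are bounded and analytic on $U$, so they extend to $\mathbb{D}$. All the
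roots $u$ lie in $\overline{\mathbb{D}}$. If $|\lambda|=1$, then
$P_{ij}(\cdot,\lambda)$ has no zeros in $U$, and it is the limit of the
zero-free functions $P_{ij}(\cdot,t\lambda)$ as $t\downarrow1$. By
Hurwitz's theorem it has no zeros at all. Thus the roots lie in
$\mathbb{D}$. By continuity, $P_{ij}(z_{i},z_{j})=0$ on $X$, and
$P_{ij}(z,u)=0$ implies $f_{j}(u)=f_{i}(z)$.

If $H_{i}=H_{j}$, then $P_{ij}$ and $P_{ji}$ have degree one. Hence
$z_{j}=\chi(z_{i})$ and $z_{i}=\widetilde{\chi}(z_{j})$ on $X$, for
analytic self-maps $\chi,\widetilde{\chi}$ of $\mathbb{D}$ which must be
inverse to each other. This proves (1).

To prove (2), let $E_{i}$ be the set of critical points of $f_{i}$. For
$k\in A\setminus\{i\}$, let $E_{k}$ be the set of $z$ such that some root
of $P_{ik}(z,\cdot)$ is a critical point of $f_{k}$. Over a compact set of
values of $z$ the roots stay in a compact subset of $\mathbb{D}$, so
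$E_{k}$ is closed and discrete. The sets $E_{k}$ are disjoint, because
$f_{i}(E_{k})$ consists of critical values of $f_{k}$. For $k\ne i$, the
zero set of $P_{ik}$ is an unramified covering of
$\mathbb{D}\setminus E_{k}$, since near each of its points there the
equation $f_{k}(u)=f_{i}(z)$ determines $u$.

Let $E=\bigcup_{k\in A}E_{k}$, let $a_{A}=(w_{0};(a_{k})_{k\in A})$, and
let $X_{A}$ be the component of $Z_{A}$ through $a_{A}$. By the preceding
paragraph, paths in $\mathbb{D}\setminus E$ lift to $X_{A}$ through the
coordinate $z_{i}$, with the homotopy lifting property. Given
$\gamma\in H_{i}$, join $a_{A}$ to $\gamma a_{A}$ by a path in $X_{A}$
avoiding the discrete set $\{z_{i}\in E\}$. Its projection is a loop at
$a_{i}$. This loop is homotopic in $\mathbb{D}\setminus E$ to a product of
loops, each of which runs to a small circle around one point of $E$, goes
around it, and returns. Such a loop is contractible in
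$\mathbb{D}\setminus E_{k}$ for all but one $k$, so its lift changes at
most one coordinate. We obtain points
\[
a_{A}=\gamma_{0}a_{A},\ \gamma_{1}a_{A},\ \dots,\ \gamma_{p}a_{A}=\gamma a_{A},
\]
with $\gamma_{0}=e$ and $\gamma_{q}\in H_{i}$, such that consecutive ones
differ in at most one coordinate. Then $\gamma$ is the product of the
elements $\gamma_{q-1}^{-1}\gamma_{q}$ and $\gamma_{p}^{-1}\gamma$, each
of which moves at most one $a_{k}$, $k\in A$.
\end{proof}

We now turn to identities of the form
\begin{equation}\label{eq:id}
1_{H_{1}}+\cdots+1_{H_{n}}=1_{K_{1}}+\cdots+1_{K_{n}},
\end{equation}
where, for the moment, $H_{i}$ and $K_{j}$ are subgroups of an arbitrary
group. Such an identity is \emph{minimal} if no nonempty proper subfamily
of its $2n$ terms forms an identity. Every identity is a sum of minimal
ones, and evaluation at $e$ shows that each of these has equally many
terms on its two sides. We use B.~H.~Neumann's lemma \cite{Neu}: no group
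is a finite union of cosets of subgroups of infinite index. Part (1) below
is related to the uniqueness of isometric embeddings into products of
complete graphs \cite{Win}.

\begin{lem}\label{lem:group}
Assume that \textup{(\ref{eq:id})} holds.
\begin{enumerate}
\item If each $H_{i}$ is generated by those of its elements which belong
to at least $n-1$ of the groups $H_{1},\dots,H_{n}$, then the $K_{j}$ are
a permutation of the $H_{i}$. This is always the case if $n\le2$.
\item If the identity is minimal, all its terms are commensurable.
\item Given the $H_{i}$, there are at most $C(n)$ possibilities for the
$K_{j}$, where $C(n)$ is a nondecreasing function of $n$ alone.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The common value of the two sides equals $n$ exactly on
$N=\bigcap H_{i}=\bigcap K_{j}$. The set where it equals $n-1$ is the
disjoint union of the sets $L_{k}=\bigcap_{i\ne k}H_{i}\setminus N$, and
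also of the sets $M_{k}=\bigcap_{j\ne k}K_{j}\setminus N$. Two elements
$x,y$ of this union lie in the same $L_{k}$ if and only if the value at
$x^{-1}y$ is at least $n-1$. The same criterion applies to the $M_{k}$.
After renumbering we therefore have $L_{k}=M_{k}$ for all $k$. The
generators of $H_{i}$ lie in $N\cup\bigcup_{k\ne i}L_{k}\subset K_{i}$.
Thus $H_{i}\subset K_{i}$ for all $i$, and (\ref{eq:id}) forces equality.

(2) Write $G\preceq G'$ if $[G:G\cap G']<\infty$. This is a preorder on
the terms. Let $\mathcal{C}$ be a maximal commensurability class of terms,
and let $N$ be the intersection of its members. By maximality, each term
outside $\mathcal{C}$ meets $N$ in a subgroup of infinite index in $N$.
Let $h$ be the sum of the indicator functions of the members of
$\mathcal{C}$, with sign $+$ for the $H_{i}$ and $-$ for the $K_{j}$. Then
$h$ is constant on each coset $xN$, and it vanishes outside the union of
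the other terms. By Neumann's lemma this union does not contain $xN$.
Hence $h=0$, and by minimality $\mathcal{C}$ contains all the terms.

(3) In minimal identities with at most $n$ terms on each side, the indices
$[G:G\cap G']$ of pairs of terms are bounded by a function of $n$.
Otherwise an ultraproduct of such identities would be a minimal identity
violating (2). Consequently the intersection of all the terms has index at
most some $B(n)$ in each of them. Now each $K_{j}$ in (\ref{eq:id})
belongs to a minimal identity, whose left side is
$\sum_{i\in S}1_{H_{i}}$ for some $S\subset\{1,\dots,n\}$. Thus $K_{j}$ is
a union of cosets of $\bigcap_{i\in S}H_{i}$, and it is contained in
$\bigcup_{i\in S}H_{i}$, which consists of at most $nB(n)$ such cosets.
This leaves at most $2^{n+nB(n)}$ possibilities for $K_{j}$.
\end{proof}

We return to the component $X$. Two disjoint sets
$A,B\subset\{1,\dots,r\}$ are \emph{balanced} if any two points of $X$
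over the same $w$ differ in as many coordinates indexed by $A$ as by $B$.
It suffices to verify this when one of the two points is $a$. Indeed, a
pair of points over the same $w$ is a point of
$Z_{(1,\dots,r,1,\dots,r)}$. The set of coordinates in which they differ
is constant on its component, and by Lemma \ref{lem:galois} this component
contains a pair of the form $(a,\gamma a)$. Thus $A$ and $B$ are balanced
if and only if
\begin{equation}\label{eq:bal}
\sum_{i\in A}(1-1_{H_{i}})=\sum_{i\in B}(1-1_{H_{i}})\quad\text{on }\Gamma,
\end{equation}
and this can be tested using any generic $w_{0}$ and any $a\in X$ over it.
We say that two sets of indices are \emph{equivalent} if there is a
bijection between them under which corresponding indices are equivalent.

\begin{lem}\label{lem:main}
Assume that $A$ and $B$ are balanced.
\begin{enumerate}
\item For each $d\in\{2,3,\dots,\infty\}$, the sets $A$ and $B$ contain
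equally many indices $i$ with $d_{i}=d$.
\item Suppose that $|A|=|B|=n$. If $n\le2$, or if no two of the $f_{i}$,
$i\in A$, have a common critical value, then $B$ is equivalent to $A$.
\item If $|A|=n$, the sets of cardinality $n$ which are balanced with $A$
fall into at most $C(n)$ equivalence classes.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma_{0}$ be the subgroup which acts trivially on all the finite
sets $Y_{i}$. It has finite index in $\Gamma$, so $\Gamma_{0}\cap H_{i}$
has infinite index in $\Gamma_{0}$ when $d_{i}=\infty$. Given an integer
$k\ge0$, Neumann's lemma provides $\gamma\in\Gamma_{0}$ such that
$\theta^{k}\gamma$ moves every $a_{i}$ with $d_{i}=\infty$. When $d_{i}$
is finite, $\theta^{k}\gamma$ moves $a_{i}$ exactly if $d_{i}\nmid k$. Let
$N_{d}$ be the number of indices of degree $d$ in $A$, minus the
corresponding number in $B$. Evaluating (\ref{eq:bal}) at
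$\theta^{k}\gamma$ gives
\[
N_{\infty}+\sum_{d<\infty,\ d\nmid k}N_{d}=0,\qquad k=0,1,2,\dots.
\]
The case $k=0$ yields $N_{\infty}=0$. Comparison with $k=1$ yields
$\sum_{d\mid k,\,d\ge2}N_{d}=0$ for all $k\ge1$, and (1) follows by
induction.

If $|A|=|B|$, then (\ref{eq:bal}) is an identity of the form
(\ref{eq:id}). For $n\le2$, part (2) follows from Lemmas
\ref{lem:group}(1) and \ref{lem:corr}(1). Under the assumption on critical
values, split the identity into minimal ones. Lemmas \ref{lem:group}(2)
and \ref{lem:corr}(2) show that Lemma \ref{lem:group}(1) applies to each
of them, and we conclude in the same way. Part (3) follows from Lemmas
\ref{lem:group}(3) and \ref{lem:corr}(1).
\end{proof}

We can now prove the factorization theorem. The measures $\rho$ and
$\sigma$ below may be point masses, and $n$ or $m$ may be zero.

\begin{thm}\label{thm:add}
Let $\rho,\sigma$ be $\boxplus$-infinitely divisible, and let
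$\mu_{1},\dots,\mu_{n},\nu_{1},\dots,\nu_{m}$ be singular measures on
$\mathbb{R}$, none of them a point mass. Assume that
\[
\rho\boxplus\mu_{1}\boxplus\cdots\boxplus\mu_{n}
=\sigma\boxplus\nu_{1}\boxplus\cdots\boxplus\nu_{m}.
\]
Then
\begin{enumerate}
\item $\sigma$ is a translate of $\rho$, $m=n$, and the $\nu_{j}$ can be
numbered so that the supports of $\mu_{j}$ and $\nu_{j}$ have the same
number of points.
\item if $n\le2$, or if no two of the functions $F_{\mu_{j}}$ have a
common critical value in $\mathbb{C}^{+}$, the $\nu_{j}$ can be numbered
so that $\nu_{j}$ is a translate of $\mu_{j}$ for every $j$.
\item given the $\mu_{j}$, there are at most $C(n)$ possibilities for
$\nu_{1},\dots,\nu_{n}$, up to order and translations.
\end{enumerate}
\end{thm}

\begin{proof}
Let $f_{1},\dots,f_{r}$ be the reciprocal Cauchy transforms of the
$\mu_{j}$ and the $\nu_{j}$, indexed by $A$ and $B$ respectively. Set
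$c_{i}=1$ for $i\in A$ and $c_{i}=-1$ for $i\in B$. Choose $\beta$ so
large that Theorem \ref{thm:BV} applies on $V_{\beta}$ to all the measures
involved, and that
\begin{equation}\label{eq:principal}
\Im f_{i}^{-1}(w)>\left(1-\frac{1}{2r}\right)\Im w,\qquad w\in V_{\beta}.
\end{equation}
The points $(w;f_{1}^{-1}(w),\dots,f_{r}^{-1}(w))$, $w\in V_{\beta}$, lie
in one component $X$ of $Z_{(1,\dots,r)}$. The function
$h=\varphi_{\sigma}-\varphi_{\rho}$ is analytic in $\mathbb{C}^{+}$, so
analytic continuation gives
\begin{equation}\label{eq:rel}
\sum_{i}c_{i}(z_{i}-w)=h(w)\quad\text{on }X.
\end{equation}
Set $\zeta=iy$ in (\ref{eq:green}), multiply by $y/2$, and let
$y\to+\infty$. Since $f_{i}$ is asymptotic to the identity along the
imaginary axis, we obtain
\begin{equation}\label{eq:sum}
\sum_{f_{i}(z)=w}\Im z\le\Im w,\qquad w\in\mathbb{C}^{+}.
\end{equation}

The component $X$ has points over every generic $w$. Hence (\ref{eq:rel})
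and (\ref{eq:sum}) give $|\Im h(w)|\le r\Im w$ on a dense set, and
therefore on $\mathbb{C}^{+}$. By reflection, $h$ is an entire function
whose imaginary part grows at most linearly, so $h$ is affine. As
$h(iy)=o(y)$, it is a real constant. Thus $\sigma$ is a translate of
$\rho$.

Choose a generic $w_{0}\in V_{\beta}$, and set $a_{i}=f_{i}^{-1}(w_{0})$.
Let $b$ be any point of $X$ over $w_{0}$. If $b_{i}\ne a_{i}$, then
(\ref{eq:principal}) and (\ref{eq:sum}) imply
\[
1-\frac{1}{r}<\frac{\Im a_{i}-\Im b_{i}}{\Im w_{0}}\le1.
\]
On the other hand, $\sum_{i}c_{i}(\Im a_{i}-\Im b_{i})=0$ by
(\ref{eq:rel}). The integer $\sum_{b_{i}\ne a_{i}}c_{i}$ therefore has
absolute value less than one, so it vanishes. In other words, $A$ and $B$
are balanced. All the degrees are at least two, and so (1) follows from
Lemma \ref{lem:main}(1).

Suppose that $i$ and $j$ are equivalent, with $z_{j}=\chi(z_{i})$ on $X$.
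Both $f_{i}^{-1}(w)/w$ and $f_{j}^{-1}(w)/w$ tend to $1$ as $w\to\infty$
in $V_{\beta}$, so $\chi(z)=z+t$ for some $t\in\mathbb{R}$. The relation
$f_{j}(z+t)=f_{i}(z)$ says that the corresponding measures are translates.
Hence (2) follows from Lemma \ref{lem:main}(2).

For (3), consider any finite number of factorizations, and include the
transforms of all their singular factors in the list $f_{1},\dots,f_{r}$.
The argument above, with $c_{i}=0$ outside $A\cup B$, shows that the index
set $B$ of each factorization is balanced with $A$. Now apply Lemma
\ref{lem:main}(3).
\end{proof}

The condition on critical values is satisfied generically, in the
following strong sense.

\begin{cor}\label{cor:generic}
Let $x_{1},\dots,x_{n}$ be free selfadjoint variables with singular
distributions, none of them a point mass. There is a countable set
$T\subset(0,+\infty)$ with the following property. If $t_{j}>0$ and
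$t_{i}/t_{j}\notin T$ for $i\ne j$, then the distribution of
$t_{1}x_{1}+\cdots+t_{n}x_{n}$ has only one factorization into finitely
many singular measures other than point masses, up to order and
translations.
\end{cor}

\begin{proof}
Dilation by $t>0$ replaces $F_{\mu}(z)$ by $tF_{\mu}(z/t)$, and so it
multiplies the countable set of critical values by $t$.
\end{proof}

Theorem \ref{thm:add} also applies to a free product of $n$ nontrivial
finite groups $G_{j}$, generated by the union of symmetric generating sets
$S_{j}\subset G_{j}\setminus\{e\}$. The spectral measure of its adjacency
operator is the free convolution of the eigenvalue distributions of the
Cayley graphs of the $G_{j}$ \cite{VDN}, and these have mean zero. Thus
the spectral measure determines $n$, and for $n=2$ it determines both
eigenvalue distributions.

Uniqueness does fail for three factors. Let $J_{t}(z)=z-t^{2}/z$, and
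define measures with four, four and two atoms by
\begin{align*}
F_{\mu_{1}}&=J_{4}\circ J_{4},&
F_{\mu_{2}}&=J_{4}\circ J_{1},&F_{\mu_{3}}&=J_{5},\\
F_{\nu_{1}}&=J_{5}\circ(J_{2}+3),&
F_{\nu_{2}}&=J_{5}\circ(J_{2}-3),&F_{\nu_{3}}&=J_{4}.
\end{align*}
The variances are $32,17,25$ in the first row and $29,29,16$ in the
second, so no $\nu_{j}$ is a translate of a $\mu_{i}$. Nevertheless,
\[
\mu_{1}\boxplus\mu_{2}\boxplus\mu_{3}=\nu_{1}\boxplus\nu_{2}\boxplus\nu_{3}.
\]
To check this, take $w$ large and positive, and use
$J_{t}^{-1}(w)=(w+\sqrt{w^{2}+4t^{2}})/2$. Put $p=J_{5}^{-1}(w)$ and
$q=J_{4}^{-1}(w)$. Then $\sum F_{\mu_{j}}^{-1}(w)=p+q+R/2$ and
$\sum F_{\nu_{j}}^{-1}(w)=p+q+R'/2$, where
\[
R=\sqrt{q^{2}+64}+\sqrt{q^{2}+4},\qquad
R'=\sqrt{p^{2}-6p+25}+\sqrt{p^{2}+6p+25}.
\]
Since $p^{2}-25=wp$ and $q^{2}-16=wq$, we have
\begin{gather*}
(q^{2}+64)(q^{2}+4)=q^{2}(w^{2}+100)=q^{2}(2p-w)^{2},\\
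(p^{2}-6p+25)(p^{2}+6p+25)=p^{2}(w^{2}+64)=p^{2}(2q-w)^{2}.
\end{gather*}
It follows that $R^{2}=100+4pq=R'^{2}$.

The singularity assumption cannot be relaxed either. Let
$\beta_{t}=(\delta_{-t}+\delta_{t})/2$ and
$\lambda=(1-\varepsilon)\delta_{0}+\varepsilon\delta_{1}$, where
$0<\varepsilon<1/2$. By the description of atoms in \cite{BV98},
$\beta_{t}\boxplus\lambda$ has atoms of total mass $1-2\varepsilon$. The
equality
\[
(\beta_{1}\boxplus\lambda)\boxplus\beta_{2}
=\beta_{1}\boxplus(\beta_{2}\boxplus\lambda)
\]
thus gives two different factorizations in which each absolutely
continuous part has mass at most $2\varepsilon$.

\section{Multiplicative Free Convolution on $\mathbb{R}_{+}$}

For a measure $\mu\ne\delta_{0}$ on $\mathbb{R}_{+}$, the role of
$F_{\mu}$ is taken by
\begin{equation}\label{eq:eta}
\eta_{\mu}(z)=1-\left(\int\frac{d\mu(t)}{1-tz}\right)^{-1},
\qquad z\in\mathbb{C}\setminus\mathbb{R}_{+}.
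\end{equation}
This function maps $\mathbb{C}^{+}$ into itself. It is inner precisely
when $\mu$ is singular, and its degree is then the number of points of the
support in $(0,+\infty)$. On $(-\infty,0)$ it has a positive derivative,
and it maps this half-line onto $(\kappa_{\mu},0)$, where
\[
\kappa_{\mu}=1-\frac{1}{\mu(\{0\})}\in[-\infty,0).
\]
Set $\Sigma_{\mu}(w)=\eta_{\mu}^{-1}(w)/w$ for $w\in(\kappa_{\mu},0)$.
According to \cite{BV93}, we have
$\Sigma_{\mu\boxtimes\nu}=\Sigma_{\mu}\Sigma_{\nu}$ for negative $w$ close
to zero. Moreover, if $\rho\ne\delta_{0}$ is $\boxtimes$-infinitely
divisible, then $\Sigma_{\rho}=\exp v_{\rho}$, where $v_{\rho}$ is
analytic in $\mathbb{C}\setminus\mathbb{R}_{+}$ and real on $(-\infty,0)$.
Dilating a measure by $t>0$ replaces $\eta_{\mu}(z)$ by $\eta_{\mu}(tz)$,
and $\Sigma_{\mu}$ by $\Sigma_{\mu}/t$.

\begin{thm}\label{thm:pos}
Let $\rho,\sigma\ne\delta_{0}$ be $\boxtimes$-infinitely divisible, and
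let $\mu_{1},\dots,\mu_{n}$, $\nu_{1},\dots,\nu_{m}$ be singular measures
on $\mathbb{R}_{+}$, none of them a point mass. If
\[
\rho\boxtimes\mu_{1}\boxtimes\cdots\boxtimes\mu_{n}
=\sigma\boxtimes\nu_{1}\boxtimes\cdots\boxtimes\nu_{m},
\]
then the conclusions of Theorem \ref{thm:add} hold with dilations in place
of translations, $\eta_{\mu_{j}}$ in place of $F_{\mu_{j}}$, and
$C(n)^{n}$ in place of $C(n)$. The numbering in \textup{(1)} can be chosen
so that, in addition, $\mu_{j}(\{0\})=\nu_{j}(\{0\})$.
\end{thm}

\begin{proof}
Let $f_{i}$ and $\kappa_{i}$ be the functions $\eta$ and the numbers
$\kappa$ of the singular factors, and define $A$, $B$, $c_{i}$ as before.
The inverse $f_{i}^{-1}$ is analytic near $(\kappa_{i},0)$. Let $X$ be the
component containing the points $(w;f_{1}^{-1}(w),\dots,f_{r}^{-1}(w))$,
for $w\in\mathbb{C}^{+}$ close to $(\max\kappa_{i},0)$. With arguments
taken in $(0,\pi)$, we have
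\begin{equation}\label{eq:relpos}
\sum_{i}c_{i}(\log z_{i}-\log w)=h(w)\quad\text{on }X,
\end{equation}
where $h=v_{\sigma}-v_{\rho}$.

In (\ref{eq:green}) set $\zeta=x+i\varepsilon$ with $x<0$, divide by
$2\varepsilon$, let $\varepsilon\downarrow0$, and integrate over $x$. The
result is
\begin{equation}\label{eq:arg}
\sum_{f_{i}(z)=w}\arg z\le\int_{\kappa_{i}}^{0}\frac{\Im w}{|t-w|^{2}}\,dt
\le\arg w.
\end{equation}
As in the additive case, we deduce that $|\Im h(w)|\le r\arg w$ on
$\mathbb{C}^{+}$. Thus $\Im h$ is a bounded harmonic function with
boundary values zero on $\mathbb{R}\setminus\{0\}$. Hence $h$ is a real
constant, and $\sigma$ is a dilate of $\rho$. Now (\ref{eq:relpos}) gives
\begin{equation}\label{eq:relarg}
\sum_{i}c_{i}\arg z_{i}=(n-m)\arg w\quad\text{on }X.
\end{equation}

Fix $x<0$ different from all the $\kappa_{i}$, and let
$S=\{i:\,\kappa_{i}<x\}$. Choose a generic $w_{0}$ close to $x$.
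Continuation along the negative axis shows that
$(w_{0};(f_{i}^{-1}(w_{0}))_{i\in S})$ lies in the component of $Z_{S}$
containing the projection of $X$. By Lemma \ref{lem:galois}, there is a
point $a\in X$ over $w_{0}$ with $a_{i}=f_{i}^{-1}(w_{0})$ for $i\in S$.
Let $b$ be any point of $X$ over $w_{0}$. If $i\in S$ and $b_{i}=a_{i}$,
then $\arg b_{i}$ is close to $\pi$. In all other cases (\ref{eq:arg})
shows that $\arg b_{i}$ is close to zero, uniformly in $b$. For $w_{0}$
sufficiently close to $x$, (\ref{eq:relarg}) therefore implies
\[
\sum_{i\in S,\ b_{i}=a_{i}}c_{i}=n-m.
\]
Taking $b=a$ gives $|A\cap S|-|B\cap S|=n-m$. Subtracting, we see that
$A\cap S$ and $B\cap S$ are balanced.

Let $A_{\kappa}$ and $B_{\kappa}$ consist of the indices in $A$ and $B$
with $\kappa_{i}=\kappa$. Varying $x$ and taking differences, we find that
$A_{\kappa}$ and $B_{\kappa}$ are balanced for every $\kappa$, and that
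$|A_{\kappa}|=|B_{\kappa}|$ when $\kappa$ is finite. When
$\kappa=-\infty$ all the degrees involved are at least two, and the same
equality follows from Lemma \ref{lem:main}(1).

Finally, suppose that $\kappa_{i}=\kappa_{j}$ and $z_{j}=\chi(z_{i})$ on
$X$. Then $f_{j}^{-1}=\chi\circ f_{i}^{-1}$ on $(\kappa_{i},0)$, so $\chi$
is an increasing bijection of $(-\infty,0)$. Hence $\chi(z)=tz$ with
$t>0$, and the corresponding measures are dilates of each other. The
theorem follows by applying Lemma \ref{lem:main} to each pair
$A_{\kappa},B_{\kappa}$. To count factorizations, we put finitely many of
them in one list, as we did for Theorem \ref{thm:add}(3).
\end{proof}

For example, the Marchenko--Pastur law $\rho$ with $\Sigma_{\rho}(w)=1-w$
is $\boxtimes$-infinitely divisible. The measure
$\rho\boxtimes\mu_{1}\boxtimes\mu_{2}$ is the limiting spectral
distribution of a square Gaussian sample covariance matrix with separable
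covariance, whose spatial and temporal spectra are $\mu_{1}$ and
$\mu_{2}$. Among singular spectra, it determines both of these up to order
and scale.

\section{Free Multiplicative Convolution on $\mathbb{T}$}

When $\mu$ is a measure on $\mathbb{T}$, formula (\ref{eq:eta}) defines an
analytic map $\eta_{\mu}:\mathbb{D}\to\mathbb{D}$ which fixes zero, and
$\eta_{\mu}'(0)$ is the first moment of $\mu$. This map is inner precisely
when $\mu$ is singular, and its degree is then the number of points in the
support. For measures with nonzero first moment,
$\Sigma_{\mu}(w)=\eta_{\mu}^{-1}(w)/w$ is analytic near zero, and
$\Sigma_{\mu\boxtimes\nu}=\Sigma_{\mu}\Sigma_{\nu}$. If such a measure
$\rho$ is $\boxtimes$-infinitely divisible, then
$\Sigma_{\rho}=\exp v_{\rho}$ with $v_{\rho}$ analytic in $\mathbb{D}$
\cite{BV92}.

\begin{thm}\label{thm:circle}
Theorem \ref{thm:add} holds for the convolution $\boxtimes$ of measures on
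$\mathbb{T}$ with nonzero first moments, with rotations in place of
translations, and with the critical values of $\eta_{\mu_{j}}$ in
$\mathbb{D}$ in place of those of $F_{\mu_{j}}$.
\end{thm}

\begin{proof}
Let $f_{i}$ be the functions $\eta$ of the singular factors, define $A$,
$B$, $c_{i}$ as before, and let $X$ be the component containing the
origin. With $h=v_{\sigma}-v_{\rho}$, we have
\begin{equation}\label{eq:relT}
\sum_{i}c_{i}(\log|z_{i}|-\log|w|)=\Re h(w)
\end{equation}
at the points of $X$ where $w\ne0$. The Schwarz lemma gives
$|w|\le|z_{i}|<1$, and therefore $|\Re h(w)|\le-r\log|w|$ on $\mathbb{D}$.
By the maximum principle $\Re h=0$, so $\sigma$ is a rotation of $\rho$.

For small $w_{0}$, the equation $f_{i}(z)=w_{0}$ has one solution $a_{i}$
with $|a_{i}|$ comparable to $|w_{0}|$, while all its other solutions stay
outside a fixed neighborhood of zero. Choose $w_{0}$ small and generic,
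and let $b\in X$ lie over $w_{0}$. Then $\log|b_{i}|/\log|w_{0}|$ is close
to $1$ if $b_{i}=a_{i}$, and close to $0$ otherwise. Dividing
(\ref{eq:relT}) by $\log|w_{0}|$, we obtain
$\sum_{b_{i}\ne a_{i}}c_{i}=0$. Thus $A$ and $B$ are balanced. An
automorphism $\chi$ with $z_{j}=\chi(z_{i})$ on $X$ fixes zero, so it is a
rotation. The conclusions now follow from Lemma \ref{lem:main}, as in
Theorem \ref{thm:add}.
\end{proof}

If the first moments of $\mu_{1}$ and $\mu_{2}$ both vanish, then
$\mu_{1}\boxtimes\mu_{2}$ is Haar measure and nothing can be recovered.
For two factors this is the only exception. To prove it we use analytic
subordination, in the form recalled in \cite[Section 4]{BW} (see
\cite{Bia,BB}). For any $\mu_{1},\mu_{2}$ on $\mathbb{T}$ there are
analytic maps $\omega_{1},\omega_{2}:\mathbb{D}\to\mathbb{D}$, fixing
zero, such that $\eta=\eta_{\mu_{1}\boxtimes\mu_{2}}$ satisfies
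\begin{equation}\label{eq:sub}
\eta=\eta_{\mu_{1}}\circ\omega_{1}=\eta_{\mu_{2}}\circ\omega_{2},
\qquad\omega_{1}(\zeta)\omega_{2}(\zeta)=\zeta\eta(\zeta).
\end{equation}

\begin{thm}
Let $\mu_{1},\mu_{2},\nu_{1},\nu_{2}$ be singular measures on
$\mathbb{T}$, none of them a point mass. If
$\mu_{1}\boxtimes\mu_{2}=\nu_{1}\boxtimes\nu_{2}$, and this measure is not
Haar measure, then $\nu_{1},\nu_{2}$ are rotations of $\mu_{1},\mu_{2}$ in
some order.
\end{thm}

\begin{proof}
First moments multiply under $\boxtimes$. By Theorem \ref{thm:circle}, we
may therefore assume that the first moments of $\mu_{1},\nu_{1}$ vanish
and those of $\mu_{2},\nu_{2}$ do not. Let $f_{1},\dots,f_{4}$ be the
functions $\eta$ of $\mu_{1},\mu_{2},\nu_{1},\nu_{2}$, and let
$\omega_{1},\dots,\omega_{4}$ be the corresponding subordination
functions. The function $\eta$ has a zero of finite order $p\ge2$ at the
origin. By (\ref{eq:sub}), $\omega_{2}$ and $\omega_{4}$ vanish there to
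order $p$, $\omega_{1}$ and $\omega_{3}$ to order one, and hence $f_{1}$
and $f_{3}$ to order $p$.

For small $\zeta\ne0$, the points
$(\eta(\zeta);\omega_{1}(\zeta),\dots,\omega_{4}(\zeta))$ lie in one
component $X$ of $Z_{(1,2,3,4)}$, and $z_{1}z_{2}=z_{3}z_{4}$ on $X$. Let
$a$ be one of these points, lying over a small generic $w_{0}$, and let
$b$ be any point of $X$ over $w_{0}$. The ratio
$\log|b_{i}|/\log|w_{0}|$ is close to $\varepsilon_{i}/p$ for $i=1,3$, and
close to $\varepsilon_{i}$ for $i=2,4$, where $\varepsilon_{i}\in\{0,1\}$.
For $i=2,4$, we have $\varepsilon_{i}=1$ exactly when $b_{i}=a_{i}$. The
relation $b_{1}b_{2}=b_{3}b_{4}$ shows that
\[
\frac{\varepsilon_{1}-\varepsilon_{3}}{p}+\varepsilon_{2}-\varepsilon_{4}
\]
is close to zero, and this forces $\varepsilon_{2}=\varepsilon_{4}$. Thus
$\{2\}$ and $\{4\}$ are balanced. By Lemma \ref{lem:main}(2),
$z_{4}=\chi(z_{2})$ on $X$ for an automorphism $\chi$ of $\mathbb{D}$.
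Letting $\zeta\to0$ gives $\chi(0)=0$. Hence $z_{4}=\lambda z_{2}$ and
$z_{3}=\overline{\lambda}z_{1}$ for some $\lambda\in\mathbb{T}$.
Consequently $f_{4}(\lambda z)=f_{2}(z)$ and
$f_{3}(\overline{\lambda}z)=f_{1}(z)$, which is the desired conclusion.
\end{proof}

\end{document}
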